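\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=1.1in]{geometry}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{maincor}[mainthm]{Corollary}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\newtheorem{cor}[lem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fu}{\mathfrak u}
\newcommand{\cF}{\mathcal F}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Isom}{Isom}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Sol}{Sol}

\title[Amenable groups times symmetric spaces]{Groups quasi-isometric to the product of an amenable group and a symmetric space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Kleiner and Leeb proved that a finitely generated group quasi-isometric to $N\times X$, with $N$ a nilpotent Lie group and $X$ a symmetric space of noncompact type, maps onto a uniform lattice in $\Isom(X)$ with kernel quasi-isometric to $N$. We prove this for every finitely generated amenable group $N$, and more generally for every compactly generated amenable unimodular group. Neither amenability nor unimodularity can be dropped. The main step is to show that every quasi-isometry between such products descends to the symmetric spaces.
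\end{abstract}

\maketitle

\section{Introduction}

Throughout, a \emph{symmetric space} is a Riemannian symmetric space of noncompact type, of positive dimension and without Euclidean factor. It may be reducible and of any rank.

\subsection*{Previous results}
Kleiner and Leeb \cite{KL01} proved the following theorem; see \cite{KL09} for a correction concerning the scaling of the factors. Let $N$ be a simply connected nilpotent Lie group and $X$ a symmetric space. Then every finitely generated group quasi-isometric to $N\times X$ maps onto a uniform lattice in $\Isom(X)$, with finitely generated kernel quasi-isometric to $N$.

Their proof uses nilpotency twice. The proof that quasi-isometries preserve the fibres $N\times\{x\}$ requires the asymptotic cones of $N$ to be homeomorphic to Euclidean spaces \cite{KL97,KKL}. The proof that the image in $\Isom(X)$ is discrete requires $N$ to have polynomial growth.

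Later work replaced $X$ by other spaces. Margolis \cite{Ma22} treated products of $\R^n$ with hyperbolic groups. Frigerio, Lafont and Sisto \cite{FLS} treated products of $\mathbb Z^n$ with non-uniform real hyperbolic lattices, and Oh \cite{Oh} extended this to products of nilpotent lattices with non-uniform rank one lattices. In all these results the amenable factor has polynomial growth. Coarse Poincar\'e duality fibres of any growth can be handled when the base has infinitely many ends \cite{MSW,Ma21}, but symmetric spaces have one end. The rigidity theorems for $\Sol$ \cite{EFW} and for polycyclic groups \cite{OA} concern the amenable factor alone. To our knowledge, the Kleiner--Leeb theorem has not been extended to any amenable $N$ of superpolynomial growth, even for $\Sol\times\mathbb H^2$.

\subsection*{New results}
Call a locally compact group \emph{geometrically amenable} if it is compactly generated, amenable and unimodular. We consider it with a word metric. Examples are all finitely generated amenable groups and all connected unimodular solvable Lie groups, including the nilpotent ones.

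\begin{mainthm}\label{A}
Let $N$ be a geometrically amenable group, $X$ a symmetric space, $\Gamma$ a finitely generated group, and $f:\Gamma\to N\times X$ a quasi-isometry. Then, after rescaling the irreducible factors of $X$, there is an exact sequence
\[
1\longrightarrow H\longrightarrow\Gamma\longrightarrow\Lambda\longrightarrow1
\]
in which $\Lambda$ is a uniform lattice in $\Isom(X)$, and $H$ is finitely generated, undistorted and quasi-isometric to $N$. The group $H$ is the largest amenable normal subgroup of $\Gamma$, and $f$ maps its cosets within uniformly bounded Hausdorff distance of fibres $N\times\{x\}$.
\end{mainthm}

There is no hypothesis on the growth, dimension, finiteness properties or asymptotic cones of $N$. The main ingredient is the next theorem. An \emph{$L$-quasi-isometry} is one with multiplicative and additive constants $L$ and with $L$-dense image.

\begin{mainthm}\label{B}
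Let $N,N'$ be geometrically amenable groups and $X,X'$ symmetric spaces. For every $L$ there is $C$ such that every $L$-quasi-isometry $N\times X\to N'\times X'$ is within distance $C$ of a map
\[
(y,x)\longmapsto (f_x(y),\bar f(x)),
\]
where $\bar f:X\to X'$ and all the maps $f_x:N\to N'$ are $C$-quasi-isometries.
\end{mainthm}

\begin{maincor}\label{C}
Let $N,N',X,X'$ be as above.
\begin{enumerate}
\item $N\times X$ is quasi-isometric to $N'\times X'$ if and only if $N$ is quasi-isometric to $N'$ and $X$ is quasi-isometric to $X'$.
\item A finitely generated group is quasi-isometric to $\Sol\times X$ if and only if it has a finite index subgroup $\Gamma_1\times\Gamma_2$, where $\Gamma_1$ is a lattice in $\Sol$ and $\Gamma_2$ acts properly and cocompactly by isometries on $X$, after rescaling its factors.
\end{enumerate}
\end{maincor}

The main theorem of the preprint \cite{OA} states that a finitely generated group quasi-isometric to a virtually polycyclic group is virtually polycyclic. Combined with Theorem~\ref{A}, it shows that $H$ is virtually polycyclic whenever $N$ is. We do not use \cite{OA} elsewhere.

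Neither amenability nor unimodularity can be dropped. An irreducible uniform lattice in $\mathrm{PSL}_2(\R)^2$ has no infinite normal subgroup of infinite index, by Margulis's normal subgroup theorem. Yet it is quasi-isometric to $N\times\mathbb H^2$, both for the unimodular group $N=\mathrm{PSL}_2(\R)$ and for the amenable group $N$ of affine maps of $\R$.

\subsection*{Method and credits}
Write $X=UA$ in Iwasawa coordinates. The amenable group $N\times UA$ acts on a compact space that encodes all quasi-isometries with given constants. An invariant measure on this space determines a linear map $\lambda$ from a maximal flat of $X$ to one of $X'$. In Section~\ref{typical} we compare a degree argument with a volume bound, and deduce that $\lambda$ maps the positive Weyl chamber into the positive Weyl chamber. Since this holds for \emph{every} invariant measure, it yields a mean value inequality for every quasi-isometry at every point. A maximum principle then gives Theorem~\ref{B}. For Theorem~\ref{A} we also replace the growth estimate of \cite{KL01} by an averaging argument.

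The use of invariant measures on spaces of quasi-isometries goes back to Shalom \cite{Sh}, building on Gromov's topological couplings. Volume comparisons in amenable groups are central in \cite{EFW}. Lemma~\ref{track} is a multiparameter form of Kaimanovich's geometric version of Oseledets' theorem \cite{Ka}. Lemma~\ref{detect} is in the spirit of the quasiflat theorems of \cite{EF,KL97}. The use of free subgroups near the identity in Section~\ref{groups} follows Carri\`ere and Ghys \cite{CG}.

\section{Conventions and three geometric lemmas}

After dividing by a compact normal subgroup, a compactly generated group is second countable and has a proper left-invariant metric which induces its topology and is quasi-isometric to a word metric \cite[Chapters 2 and 4]{CH}. We always use such metrics, and sum metrics on products of groups. We write $|g|=d(e,g)$, and $\vol$ for Haar measure. Balls are closed, and their volume grows at most exponentially. The letter $C$ denotes constants that may change from line to line.

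We identify $X$ with the Iwasawa subgroup $S=UA$ of $\Isom(X)^0$, which acts simply transitively. Let $\fa$ be the Lie algebra of $A$, let $r=\dim\fa$, and let $\Sigma$ be the set of positive restricted roots. Let $\fa_+$ be the open positive chamber, and $\fu=\bigoplus_{\alpha\in\Sigma}\fu_\alpha$ the Lie algebra of $U$. For $x\in\fa$ put $a^x=\exp(-x)$, so that
\begin{equation}\label{conj}
a^{-x}\exp\Big(\sum Y_\alpha\Big)a^{x}=\exp\Big(\sum e^{\alpha(x)}Y_\alpha\Big).
\end{equation}
We use primes for the corresponding objects of $X'$, but write $a^x$ also for $x\in\fa'$. We need the following standard facts; see \cite{Eb} for background.

\begin{itemize}
\item[(F1)] The map $h:S\to\fa$, $h(ua^x)=x$, is a $1$-Lipschitz homomorphism. For $s\in S$, the map $x\mapsto sa^x$ is an isometry onto a maximal flat. For $v\in\overline{\fa_+}$, right multiplication by $a^{-v}$ is $1$-Lipschitz.
\item[(F2)] For $Y\in\fu$ we have $C^{-1}\log(1+\|Y\|)-C\le|\exp Y|\le C\log(1+\|Y\|)+C$.
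\item[(F3)] Every Busemann function vanishing at $e$ has the form $p\mapsto\langle v,h(kp)\rangle$, where $v\in\overline{\fa_+}$ is a unit vector and $k$ is an isometry fixing $e$. (A Busemann function decreases along its ray.)
\item[(F4)] The roots span $\fa^*$, and $\langle v,x\rangle>0$ for all $v\in\overline{\fa_+}\setminus\{0\}$ and $x\in\fa_+$.
\end{itemize}
By (F1), $|ua^x|\ge\max(|x|,|u|-|x|)\ge|u|/2$ for $u\in U$. From \eqref{conj} and (F2) we also get:
\begin{itemize}
\item[(F5)] Let $u=\exp\sum Y_\alpha$ and $x\in\fa$. If $\alpha(x)\le0$ whenever $Y_\alpha\ne0$, then $d(a^{nx},ua^{nx})$ stays bounded as $n\to+\infty$. Otherwise it grows at least linearly.
\end{itemize}

\begin{lem}\label{smooth}
Let $Z$ be a group metrized as above, and $E$ a Banach space or a Hadamard manifold. If $f:Z\to E$ satisfies $d(fz_1,fz_2)\le Ld(z_1,z_2)+L$, then $f$ is within distance $C$ of a $C$-Lipschitz map, where $C=C(Z,L)$.
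\end{lem}

\begin{proof}
Take a maximal $1$-separated set $P\subset Z$. For $z\in Z$, the weights $\max(0,2-d(z,p))$, $p\in P$, have sum between $1$ and a constant. Normalize them, and send $z$ to the barycentre of the points $f(p)$ with these weights. This barycentre is within $3L$ of $f(z)$. The barycentre map is $1$-Lipschitz for the $L^1$-Wasserstein distance \cite{St}, which gives the Lipschitz bound at distances at most $1$. At larger distances the bound follows from the closeness to $f$.
\end{proof}

A function of $x\in\fa$ is $o(|x|)$ if for each $\eps>0$ its size is at most $\eps|x|+C_\eps$.

\begin{lem}\label{track}
Let $\lambda:\fa\to\fa'$ be linear, and let $\varphi:\fa\to S'$ be Lipschitz with $h'\varphi(x)=\lambda x+o(|x|)$. Then there is $u\in U'$ with $d(\varphi(x),ua^{\lambda x})=o(|x|)$.
\end{lem}

\begin{proof}
We will modify $\varphi$ by left translations from $U'$ and by perturbations of size $o(|x|)$. These operations preserve the property
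\begin{equation}\label{slow}
\sup_{|y-x|\le1}d(\varphi(x),\varphi(y))=o(|x|).
\end{equation}
List $\Sigma'$ as $\beta_1,\dots,\beta_k$ in order of nondecreasing height, and let $U_j=\exp\bigoplus_{i\ge j}\fu'_{\beta_i}$. The $\beta_j$-component of the logarithm is a homomorphism $U_j\to\fu'_{\beta_j}$ with kernel $U_{j+1}$. We arrange inductively that $\varphi(x)=w(x)a^{\lambda x}$ with $w(x)\in U_j$. For $j=1$ this is possible by the hypothesis on $h'\varphi$. The case $j=k+1$ is the lemma.

Suppose it holds for $j$. Let $Y(x)$ be the $\beta_j$-component of $\log w(x)$, and let $\ell=\beta_j\circ\lambda$. For $|y-x|\le1$, the element $a^{-\lambda x}w(x)^{-1}w(y)a^{\lambda x}$ has length $o(|x|)$ by \eqref{slow}. So \eqref{conj} and (F2) give
\[
\|Y(y)-Y(x)\|\le e^{-\ell(x)+o(|x|)}.
\]
If $\ell=0$, put $Y_\infty=0$ and sum this estimate along the segment from $0$ to $x$. If $\ell\neq0$, choose a unit vector $v$ with $\ell(v)>0$. The estimate shows that $Y(x+nv)$ converges to a limit $Y_\infty$ independent of $x$, and we sum it along this ray. In both cases
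\[
\|Y(x)-Y_\infty\|\le e^{-\ell(x)+o(|x|)}.
\]
After translating by $\exp(-Y_\infty)$ we have $Y_\infty=0$. Now replace $w(x)$ by $w(x)\exp(-Y(x))\in U_{j+1}$. This moves $\varphi(x)$ by $|\exp(-e^{\ell(x)}Y(x))|=o(|x|)$.
\end{proof}

Define $\Pi:X\to\fa$ by letting $a^{\Pi(p)}$ be the point of the flat $A$ nearest to $p$. This map is smooth and $1$-Lipschitz.

\begin{lem}\label{detect}
Let $B\subset\R^r$ be a ball and $K,\kappa>0$. There is $C$ with the following property for all $n\ge1$. If $q:B\to X$ is $Kn$-Lipschitz and $\Pi q(B)$ contains a ball of radius $\kappa n$, then some point of $q(B)$ is within $C$ of $A$.
\end{lem}

\begin{proof}
Let $d(p,A)=t\ge2$, and let $\sigma:[0,t]\to X$ be the shortest geodesic from $A$ to $p$. The operator $\mathcal R=-R(\cdot,\dot\sigma)\dot\sigma$ is parallel, positive semidefinite and uniformly bounded. Identify the tangent space of $A$ at $\sigma(0)$ with $\fa$. Then
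\[
\langle\mathcal Rx,x\rangle=\sum_{\alpha\in\Sigma}\alpha(x)^2|v_\alpha|^2\qquad(x\in\fa),
\]
where $\dot\sigma(0)=\sum v_\alpha$ is the root decomposition of this unit normal vector. Fix $\alpha$ with $|v_\alpha|^2\ge1/\#\Sigma$.

Move $p$ in the direction of a unit vector $w$. The shortest geodesics to $A$ give a Jacobi field $J$ with $J(t)=w$ and $J(0)=d\Pi(w)$. Since $A$ is totally geodesic, $J'(0)$ is normal to $A$. So $g=|J|^2$ satisfies
\[
g'(0)=0,\qquad g(t)=1,\qquad g''=2|J'|^2+2|\mathcal R^{1/2}J|^2.
\]
Convexity gives $\int_0^1g''=g'(1)\le1/(t-1)$. Hence
\[
|\mathcal R^{1/2}J(0)|\le\int_0^1|\mathcal R^{1/2}J|+C\int_0^1|J'|\le Ct^{-1/2}.
\]
Thus $d\Pi$ maps the unit ball of $T_pX$ into $\{x\in\fa:|x|\le1,\ |\alpha(x)|\le Ct^{-1/2}\}$, a set of volume at most $Ct^{-1/2}$.

If $q(B)$ stays at distance at least $t\geq 2$ from $A$, the area formula now gives $(\kappa n)^r\le C\vol(B)(Kn)^rt^{-1/2}$. This bounds $t$ independently of $n$.
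\end{proof}

\section{The space of splittings}

Let $N$ be geometrically amenable. Put
\[
Z=N\times S,\qquad M=N\times A\subset Z,
\]
and let $\pi:Z\to S$ be the projection. Both groups are amenable. The group $M$ is also unimodular, and $A$ is central in it.

An \emph{$L$-splitting} is a pair $\omega=(\phi,D)$, consisting of a map $\phi:Z\to S'$ with $\phi(e)=e$ and a pseudometric $D$ on $Z$, such that:
\begin{itemize}
\item[(S1)] $L^{-1}d(z_1,z_2)-L\le D(z_1,z_2)+d(\phi z_1,\phi z_2)\le Ld(z_1,z_2)$ for all $z_1,z_2\in Z$;
\item[(S2)] for all $z\in Z$ and $p\in S'$ there is $z^*\in Z$ with $D(z,z^*)+d(\phi z^*,p)\le L$.
\end{itemize}

A quasi-isometry $f=(f_1,f_2):Z\to N'\times X'$ gives a splitting as follows. Embed $N'$ isometrically in a Banach space. By Lemma~\ref{smooth}, there are Lipschitz maps $\theta,\phi$ at bounded distance from $f_1,f_2$. Put $D(z_1,z_2)=\|\theta z_1-\theta z_2\|$, and translate $\phi$ so that $\phi(e)=e$. For (S2), take $z^*$ with $f_1(z^*)$ near $f_1(z)$ and $\phi(z^*)$ near $p$. The resulting $L$ depends only on the spaces and the constants of $f$.

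Given a splitting, write $[z,p]$ for a choice of $z^*$ in (S2). By (S1), it is unique up to bounded error, and
\begin{equation}\label{bracket}
d([z_1,p_1],[z_2,p_2])\le C\big(d(z_1,z_2)+d(p_1,p_2)+1\big),\qquad d([z,\phi z],z)\le C.
\end{equation}

Let $\Omega=\Omega_L$ be the space of $L$-splittings, with the topology of locally uniform convergence. It is compact and metrizable by the Arzel\`a--Ascoli theorem. (Condition (S2) passes to limits because (S1) bounds $z^*$.) The group $Z$ acts continuously on the right by
\[
(\phi,D)g=\big(\phi(g)^{-1}\phi(g\,\cdot),\ D(g\,\cdot,g\,\cdot)\big).
\]
The continuous function $c(\omega,g)=h'(\phi(g))\in\fa'$ satisfies
\[
c(\omega,g_1g_2)=c(\omega,g_1)+c(\omega g_1,g_2),\qquad |c(\omega,g)|\le L|g|.
\]
In particular,
\begin{equation}\label{commute}
c(\omega g,a)-c(\omega,a)=c(\omega a,g)-c(\omega,g)\qquad(g\in M,\ a\in A).
\end{equation}
Each $Z$-invariant probability measure $\nu$ on $\Omega$ defines a linear map
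\[
\lambda_\nu:\fa\to\fa',\qquad\lambda_\nu(x)=\int c(\omega,a^x)\,d\nu(\omega).
\]

\section{Typical splittings}\label{typical}

Fix an ergodic $Z$-invariant probability measure $\nu$ on $\Omega$, and write $\lambda=\lambda_\nu$. This section proves the following.

\begin{prop}\label{roots}
We have $r'\le r$. If $r'=r$, then $\lambda$ is an isomorphism, and every $\alpha\in\Sigma$ is a positive multiple of $\beta\circ\lambda$ for some $\beta\in\Sigma'$.
\end{prop}

\subsection{The image of the flat $A$}
For $x\in\fa$, Birkhoff's theorem shows that $\lim_n c(\omega,a^{nx})/n$ exists almost everywhere. The limit is $M$-invariant by \eqref{commute}. An $A$-invariant $L^2$ function is also $U$-invariant by Mautner's lemma, since $a^{nv}ua^{-nv}\to e$ for $u\in U$ and $v\in\fa_+$. So the limit is the constant $\lambda x$. Using a countable dense set of $x$ and the Lipschitz bound, we see that the $M$-invariant Borel set
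\[
\Omega^\lambda=\{\omega: c(\omega,a^x)=\lambda x+o(|x|)\}
\]
has full measure. For $\omega\in\Omega^\lambda$, Lemma~\ref{track} gives $u=u_\omega\in U'$ with
\begin{equation}\label{tracking}
d(\phi(a^x),u a^{\lambda x})=o(|x|).
\end{equation}

Call $\lambda$ \emph{regular} if $\beta\circ\lambda\ne0$ for all $\beta\in\Sigma'$. In that case $u_\omega$ is unique by (F5). It is then a Borel function of $\omega$, since its graph is Borel. For $g\in M$, the point $\phi(ga^x)=\phi(a^xg)$ is within $L|g|$ of $\phi(a^x)$, so uniqueness also gives
\begin{equation}\label{equiv}
\phi(g)u_{\omega g}A'=u_\omega A'.
\end{equation}

\subsection{A volume bound}
For $\omega\in\Omega^\lambda$ and $g\in M$ we define a subset $\cF_\omega(g)$ of a maximal flat of $X'$, in one of two ways:
\begin{itemize}
\item[(I)] $\cF_\omega(g)=\{\phi(g)a^{-v}:v\in\overline{\fa'_+}\}$;
\item[(II)] $\cF_\omega(g)=u_\omega A'$, provided that $\lambda$ is regular.
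\end{itemize}
The first choice will serve to prove that $\lambda$ is regular. For either choice, put
\[
\Delta_\omega(g_1,g_2)=D(g_1,g_2)+d\big(\phi(g_1),\cF_\omega(g_2)\big)\qquad(g_1,g_2\in M).
\]
This is Borel in $\omega$, and $L$-Lipschitz in each $g_i$ by (S1) and (F1). It satisfies $\Delta_{\omega g}(g_1,g_2)=\Delta_\omega(gg_1,gg_2)$ for $g\in M$; in case (II) this uses \eqref{equiv}.

\begin{lem}\label{thin}
For either choice, almost every $\omega$ has the following property. Let $E_n\subset M$ be nonempty $1$-separated sets, with $n$ ranging over an infinite set of positive integers. Suppose that for each $g\in E_n$ there is $x\in\fa$ with
\[
|g|+|x|=O(n),\qquad \Delta_\omega(a^x,g)=o(n),
\]
uniformly in $g$. Then $\log\#E_n=o(n)$.
\end{lem}

\begin{proof}
Let $0<\eps\le1$. We first show that, with $C$ independent of $\omega$, $\eps$ and $n$,
\begin{equation}\label{incoming}
\vol\{g\in M:|g|\le n,\ \Delta_\omega(g,e)\le\eps n\}\le Cn^{r'}e^{C\eps n}.
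\end{equation}
The set $\cF_\omega(e)\cap B(e,(L+1)n)$ lies in a flat, so it has a $1$-net with at most $Cn^{r'}$ points. For $g$ as in \eqref{incoming}, the point $\phi(g)$ is within $\eps n+1$ of a net point. If $g_1,g_2$ belong to the same net point, then $D(g_1,g_2)\le2\eps n$ and $d(\phi g_1,\phi g_2)\le2\eps n+2$. So $d(g_1,g_2)\le C(\eps n+1)$ by (S1). The exponential bound on volumes of balls gives \eqref{incoming}.

Next we exchange the two arguments of $\Delta$. Since $\nu$ is invariant,
\[
\nu\{\omega:\Delta_\omega(e,g)\le\eps n\}=\nu\{\omega:\Delta_\omega(g^{-1},e)\le\eps n\}.
\]
Since $M$ is unimodular, inversion preserves its Haar measure. So by Fubini's theorem the function
\[
V_{n,\eps}(\omega)=\vol\{g\in M:|g|\le n,\ \Delta_\omega(e,g)\le\eps n\}
\]
has integral at most $Cn^{r'}e^{C\eps n}$. The set
\[
W_{n,\eps}(\omega)=\{(x,g)\in\fa\times M:|x|\le n,\ d(a^x,g)\le n,\ \Delta_\omega(a^x,g)\le\eps n\}
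\]
has volume $\int_{|x|\le n}V_{n,\eps}(\omega a^x)\,dx$, so its mean volume is at most $Cn^{r+r'}e^{C\eps n}$. By Markov's inequality and the Borel--Cantelli lemma, for almost every $\omega$ and every rational $\eps\in(0,1]$,
\[
\vol W_{n,\eps}(\omega)\le e^{(C+1)\eps n}\quad\text{for all large }n.
\]

Now let $E_n$ be as in the statement. The balls of radius $1/3$ about the pairs $(x,g)$, one for each $g\in E_n$, are disjoint and have a fixed positive volume. There is an integer $K$ such that, for every $\eps$, they lie in $W_{Kn,\eps}(\omega)$ once $n$ is large. Hence $\limsup\frac1n\log\#E_n\le(C+1)K\eps$ for every rational $\eps\in(0,1]$.
\end{proof}

Call $\omega\in\Omega^\lambda$ \emph{typical} if it satisfies Lemma~\ref{thin} for choice (I), and also for choice (II) when $\lambda$ is regular.

\subsection{Blow-downs}
Fix a typical $\omega$, and $u$ as in \eqref{tracking}. By \eqref{bracket} and Lemma~\ref{smooth}, there is a Lipschitz map $\psi:\fa\times S'\to S$ at bounded distance from $(x,p)\mapsto\pi[a^x,p]$. Define
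\[
\Psi_n:\fa\times\fa'\to\fa,\qquad \Psi_n(x,x')=\tfrac1n\Pi\,\psi(nx,ua^{nx'}).
\]
These maps are uniformly Lipschitz, and $\Psi_n(0,0)\to0$. A \emph{blow-down} is a locally uniform limit of a subsequence. By \eqref{bracket} and \eqref{tracking}, every blow-down $\Psi$ satisfies
\begin{equation}\label{graph}
\Psi(x,\lambda x)=x.
\end{equation}

The next lemma is the key step. A wall in a flat of $X'$ has exponentially many well separated parallel copies within distance $n$. If $\Psi$ had nonzero degree over a wall, each copy would produce its own point of $M$, and this would contradict Lemma~\ref{thin}.

\begin{lem}\label{push}
Let $\Psi$ be a blow-down, $O\subset\R^r$ an open set, and $\gamma=(\gamma_1,\gamma_2):O\to\fa\times\fa'$ a Lipschitz map. Suppose that $\beta\circ\gamma_2$ is constant for some $\beta\in\Sigma'$. Suppose also that either \textup{(I)} $\gamma_2=\lambda\circ\gamma_1$, or \textup{(II)} $\lambda$ is regular. Then the derivative of $\Psi\circ\gamma$ is singular wherever it exists.
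\end{lem}

\begin{proof}
Suppose that the derivative is invertible at some point. By degree theory, there are a small ball $B\subset O$ about that point and $\kappa>0$ such that the image of every continuous map $B\to\fa$ within $\kappa$ of $\Psi\circ\gamma$ contains a ball of radius $\kappa$. Below, $n$ runs through the subsequence defining $\Psi$.

Let $b$ be the constant value of $\beta\circ\gamma_2$. Fix a nonzero $Y\in\fu'_\beta$, and $v\in\fa'_+$ with $\operatorname{Lip}(\psi)|v|<\kappa/2$. For $s\in[0,1]$ and $t\in B$ put
\[
p_{n,s}(t)=u\,a^{n\gamma_2(t)}\exp(sY)\,a^{nv}=u\exp(se^{-nb}Y)\,a^{n\gamma_2(t)+nv},
\]
and let $q_{n,s}(t)=\psi(n\gamma_1(t),p_{n,s}(t))$. All the estimates that follow are uniform in $s$.

The second formula for $p_{n,s}$ shows that $q_{n,s}$ is $O(n)$-Lipschitz. The first shows that $p_{n,s}(t)$ is within $n|v|+O(1)$ of $ua^{n\gamma_2(t)}$. So for large $n$, the map $\frac1n\Pi q_{n,s}$ is within $\kappa$ of $\Psi\circ\gamma$. By Lemma~\ref{detect}, there is $t_s\in B$ with $d(q_{n,s}(t_s),A)=O(1)$.

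Put $x_s=n\gamma_1(t_s)$ and $p_s=p_{n,s}(t_s)$, suppressing $n$ from the notation. Then $[a^{x_s},p_s]$ is at bounded distance from a point $g_s\in M=N\times A$. Therefore
\begin{equation}\label{gs}
D(a^{x_s},g_s)+d(\phi(g_s),p_s)=O(1),
\end{equation}
and (S1) gives $|g_s|+|x_s|=O(n)$.

We claim that $\Delta_\omega(a^{x_s},g_s)=o(n)$, where $\Delta$ is defined by choice (I) or (II) according to the case. In case (II), this follows from \eqref{gs} and \eqref{tracking}. In case (I), by (F1) and \eqref{gs}, the point $\phi(g_s)a^{-nv}\in\cF_\omega(g_s)$ is at bounded distance from
\[
p_sa^{-nv}=ua^{\lambda x_s}\exp(sY).
\]
By \eqref{tracking}, this is within $o(n)$ of $\phi(a^{x_s})$. The claim follows.

On the other hand, \eqref{conj} gives
\[
p_s^{-1}p_{s'}\in\exp\big((s'-s)e^{n\beta(v)}Y\big)A'.
\]
By (F2) and the inequality $|wa^x|\ge|w|/2$ for $w\in U'$, the distances $d(p_s,p_{s'})$ tend to infinity uniformly over pairs with $|s-s'|\ge e^{-n\beta(v)/2}$. By \eqref{gs}, so do the distances $d(g_s,g_{s'})$. So for large $n$, the points $g_s$ include a $1$-separated set of size at least $e^{n\beta(v)/2}$. As $\beta(v)>0$, this contradicts Lemma~\ref{thin}.
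\end{proof}

\subsection{Proof of Proposition~\ref{roots}}
Let $\omega$ be typical and let $\Psi$ be a blow-down.

\smallskip\noindent
\emph{Step 1: $\lambda$ is regular.}
If $\beta\circ\lambda=0$, then case (I) of Lemma~\ref{push} applies to $\gamma(x)=(x,\lambda x)$. This contradicts \eqref{graph}. From now on, case (II) is available.

\smallskip\noindent
\emph{Step 2: $r'\le r$, and $\lambda$ is invertible if $r'=r$.}
For each $v\in\fa'$, the Lipschitz map $x\mapsto\Psi(x,\lambda x+v)$ is at bounded distance from the identity, by \eqref{graph}. It is therefore surjective, so its Jacobian is nonzero on a set of positive measure. By the theorems of Rademacher and Fubini, there is a point where $\Psi$ has a derivative $T$ such that $x\mapsto T(x,\lambda x)$ is invertible. In particular $T$ is surjective, and $\dim\ker T=r'$.

Apply Lemma~\ref{push} to affine maps $\gamma$ through this point. It shows that, for each $\beta\in\Sigma'$, the restriction of $T$ to the hyperplane $\fa\times\ker\beta$ is not surjective. So each of these hyperplanes contains $\ker T$. The roots span the dual of $\fa'$, so $\ker T\subset\fa\times\{0\}$, and $r'\le r$.

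If $r'=r$, then $\ker T=\fa\times\{0\}$. Hence $x\mapsto T(0,\lambda x)$ is invertible, and so is $\lambda$. Assume $r'=r$ from now on.

\smallskip\noindent
\emph{Step 3: for every typical $\omega$ and every $x\in\fa$,}
\begin{equation}\label{recover}
d\big(\pi[e,\phi(a^{nx})],\,a^{nx}\big)=o(n).
\end{equation}
Choose linearly independent roots $\beta_1,\dots,\beta_r\in\Sigma'$. For $x_0\in\fa$ and $\delta>0$, consider the parallelotope
\[
Q=\{x\in\fa:|\beta_i\lambda(x-x_0)|\le\delta\text{ for all }i\}
\]
and the homotopy $H_t(x)=\Psi(tx,\lambda x)$, $0\le t\le1$. By \eqref{graph}, $H_1$ is the identity.

On each open $(r-1)$-dimensional face $F$ of $Q$, some $\beta_i\circ\lambda$ is constant. So Lemma~\ref{push} applies to $\gamma(t,x)=(tx,\lambda x)$ on the $r$-dimensional set $(0,1)\times F$. By the area formula, the image of $[0,1]\times\partial Q$ under the homotopy has measure zero. Homotopy invariance of degree shows that $H_0|_Q$ has degree one over almost every point of $Q$. So the compact set $H_0(Q)$ contains $Q$. Letting $\delta\to0$ gives $H_0(x_0)=x_0$.

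This holds for every blow-down. Hence the maps $x\mapsto\Psi_n(0,\lambda x)$ converge to the identity locally uniformly, along the full sequence. Put $q_n(x)=\psi(0,ua^{n\lambda x})$, and fix $x$ and $\delta>0$. For large $n$, Lemma~\ref{detect} gives $x_n\in B(x,\delta)$ with $d(q_n(x_n),A)=O(1)$. Since $\Pi q_n(x_n)=nx_n+o(n)$, we get $d(q_n(x_n),a^{nx_n})=o(n)$. So
\[
d(q_n(x),a^{nx})\le C\delta n+o(n),
\]
with $C$ independent of $\delta$. Letting $\delta\to0$, and using \eqref{tracking} and \eqref{bracket}, we obtain \eqref{recover}.

\smallskip\noindent
\emph{Step 4: the roots.}
Let $\alpha\in\Sigma$, and let $w=\exp Y$ with $0\ne Y\in\fu_\alpha$. Since $\nu$ is $w$-invariant, we can choose $\omega=(\phi,D)$ such that both $\omega$ and $\omega w$ are typical. By Lemma~\ref{track}, there are $u,u_1\in U'$ with
\begin{equation}\label{two}
d(\phi(a^x),ua^{\lambda x})=o(|x|),\qquad d(\phi(wa^x),u_1a^{\lambda x})=o(|x|).
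\end{equation}
Written in terms of $\omega$, statement \eqref{recover} for $\omega w$ says that
\begin{equation}\label{recoverw}
d\big(\pi[w,\phi(wa^{nx})],\,wa^{nx}\big)=o(n).
\end{equation}

Suppose that $u=u_1$. By \eqref{two} and \eqref{bracket}, the points $[e,\phi(a^{nx})]$ and $[w,\phi(wa^{nx})]$ are at distance $o(n)$. Then \eqref{recover} and \eqref{recoverw} give $d(a^{nx},wa^{nx})=o(n)$ for every $x$. This contradicts (F5) when $\alpha(x)>0$.

So $\log(u^{-1}u_1)$ has a nonzero $\beta$-component for some $\beta\in\Sigma'$. If $\alpha(x)\le0$, then $d(a^{nx},wa^{nx})$ is bounded, so \eqref{two} gives $d(ua^{n\lambda x},u_1a^{n\lambda x})=o(n)$. By (F5), $\beta(\lambda x)\le0$. Thus the nonzero functional $\beta\circ\lambda$ is nonpositive on the half-space $\{\alpha\le0\}$. It is therefore a positive multiple of $\alpha$. \qed

\section{Proof of Theorem~\ref{B}}

Assume that $N$ and $N'$ are geometrically amenable, and that $N\times X$ is quasi-isometric to $N'\times X'$. Fix $L$ such that $\Omega=\Omega_L$ is nonempty.

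\begin{cor}\label{chamber}
Every $Z$-invariant probability measure $\nu$ on $\Omega$ satisfies $\lambda_\nu(\fa_+)\subset\fa'_+$.
\end{cor}

\begin{proof}
Ergodic invariant measures exist because $Z$ is amenable. So $r'\le r$ by Proposition~\ref{roots}. Exchanging the two products gives $r=r'$.

Let $m(X)$ be the number of distinct rays $\R_{>0}\alpha$, $\alpha\in\Sigma$. Proposition~\ref{roots} gives $m(X)\le m(X')$, and equality follows by symmetry. So for every ergodic $\nu$, the map $\beta\mapsto\beta\circ\lambda_\nu$ is a bijection between the two sets of rays. Hence $\lambda_\nu(\fa_+)=\fa'_+$. The general case follows by ergodic decomposition, because $\fa'_+$ is defined by finitely many strict linear inequalities.
\end{proof}

We now deduce a statement about all splittings and all points.

\begin{lem}\label{mean}
There is a compactly supported probability measure $\mu$ on $S$ such that
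\[
\int b(\phi(zs))\,d\mu(s)\ge b(\phi(z))+1
\]
for every $(\phi,D)\in\Omega$, every $z\in Z$, and every Busemann function $b$ on $X'$.
\end{lem}

\begin{proof}
The space $\Omega$ is invariant under $Z$, and under $(\phi,D)\mapsto(k\circ\phi,D)$ for isometries $k$ of $X'$ fixing $e$. By (F3), it therefore suffices to find $\mu$ with $\int\langle v,c(\omega,s)\rangle\,d\mu(s)\ge1$ for all $\omega\in\Omega$ and all unit vectors $v\in\overline{\fa'_+}$.

Fix $x_0\in\fa_+$ and put $a=a^{x_0}$. Let $B\subset U$ be a compact set of Haar measure one. We claim that for some $n$ we can take $\mu$ to be the law of $wa^n$, with $w$ uniform in $B$. If not, then for each $n$ there are $\omega_n$ and $v_n$ with
\[
\int_B\langle v_n,c(\omega_n,wa^n)\rangle\,dw<1.
\]
Define probability measures on $\Omega$ by
\[
\nu_n=\frac1n\sum_{j=0}^{n-1}\int_B\delta_{\omega_nwa^j}\,dw.
\]
The cocycle identity gives $\int\langle v_n,c(\omega,a)\rangle\,d\nu_n\le C/n$. Pass to a subsequence with $v_n\to v$ and $\nu_n\to\nu$. Then
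\begin{equation}\label{bad}
\int\langle v,c(\omega,a)\rangle\,d\nu(\omega)\le0.
\end{equation}
The measure $\nu$ is clearly $a$-invariant. It is also $U$-invariant. Indeed, for $u\in U$ we have $wa^ju=wu_ja^j$, where $u_j=a^jua^{-j}\to e$, and the Haar measure of $Bu_j\mathbin\triangle B$ tends to zero.

So the set of probability measures that are invariant under $U$ and $a$ and satisfy \eqref{bad} is nonempty, compact and convex. The group $M$ preserves this set, because $M$ normalizes $U$, centralizes $a$, and satisfies \eqref{commute}. As $M$ is amenable, it fixes a measure $\nu^*$ in the set. Then $\nu^*$ is $Z$-invariant and $\langle v,\lambda_{\nu^*}(x_0)\rangle\le0$. This contradicts Corollary~\ref{chamber} and (F4).
\end{proof}

\begin{prop}\label{bounded}
There is $R_1$ such that $\operatorname{diam}\phi(N\times\{x\})\le R_1$ for all $(\phi,D)\in\Omega$ and all $x\in S$.
\end{prop}

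\begin{proof}
Choose $R$ with $L|s|\le R$ on the support of $\mu$. For distinct $p,q\in X'$, let $b_{p,q}$ be the Busemann function of the ray from $p$ through $q$, with $b_{p,q}(p)=0$. It is $1$-Lipschitz and $b_{p,q}(q)=-d(p,q)$, so
\begin{equation}\label{bus}
d(o,q)\ge d(p,q)+b_{p,q}(o)\qquad(o\in X').
\end{equation}

If $d(q,q')\le R$ and $d(p,q)\to\infty$, then the angle at $p$ between $q$ and $q'$ tends to zero uniformly, by nonpositive curvature. Busemann functions depend continuously on the direction of the ray, and $X'$ is homogeneous. So there is $R_1>R$ such that $|b_{p,q}-b_{p,q'}|\le1$ on $B(p,R)$ whenever $d(p,q)\ge R_1$ and $d(q,q')\le R$.

Suppose that $d(p_1,p_2)\ge R_1$ and $d(p_i,q_i)\le R$ for $i=1,2$. Two applications of \eqref{bus} give
\begin{equation}\label{expand}
\begin{split}
d(q_1,q_2)&\ge d(p_1,q_2)+b_{p_1,q_2}(q_1)\\
&\ge d(p_1,p_2)+b_{p_2,p_1}(q_2)+b_{p_1,p_2}(q_1)-1.
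\end{split}
\end{equation}

Fix $y_1,y_2\in N$, and put $F(x)=d(\phi(y_1,x),\phi(y_2,x))$ for $x\in S$. This function is bounded by $Ld(y_1,y_2)$. Suppose that $F(x)\ge R_1$. Apply \eqref{expand} with $p_i=\phi(y_i,x)$ and $q_i=\phi(y_i,xs)$, and integrate over $s$. By Lemma~\ref{mean},
\[
\int F(xs)\,d\mu(s)\ge F(x)+1.
\]
So $F(xs)\ge F(x)+1$ for some $s$. Repeating this contradicts the boundedness of $F$. Hence $F<R_1$ everywhere.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{B}]
Let $f=(f_1,f_2)$ be the quasi-isometry, and $g=(g_1,g_2)$ a quasi-inverse. Apply Proposition~\ref{bounded} to the splittings they define. It shows that $f_2(y,x)$ is uniformly close to $\bar f(x):=f_2(e,x)$, and that $g_2(y',x')$ is uniformly close to $\bar g(x'):=g_2(e,x')$. The maps $\bar f,\bar g$ are coarsely Lipschitz and coarsely inverse to each other, so they are quasi-isometries.

The map $f_x=f_1(\cdot,x)$ is a quasi-isometric embedding, because $f_2(\cdot,x)$ has bounded image. It is coarsely onto, because $g(y',\bar f(x))$ is close to $N\times\{x\}$ for every $y'\in N'$. All constants depend only on the spaces and the constants of $f$.
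\end{proof}

\section{Proof of Theorem~\ref{A} and Corollary~\ref{C}}\label{groups}

We use three published theorems.
\begin{itemize}
\item[(T1)] (Kleiner--Leeb \cite[Theorem 1.5]{KL09}.) A cobounded quasi-action on a symmetric space is quasi-conjugate to an isometric action on it, after rescaling the irreducible factors.
\item[(T2)] (Borel density, see \cite{Fu}.) Let $G$ be a connected semisimple Lie group without compact factors, and $J$ a closed subgroup such that $G/J$ has an invariant probability measure. In any finite-dimensional representation of $G$, every $J$-invariant subspace is $G$-invariant.
\item[(T3)] (Breuillard--Gelander \cite[Theorem 1.1]{BG}.) A dense subgroup of a nontrivial connected semisimple real Lie group contains a dense free subgroup.
\end{itemize}

\smallskip\noindent
\emph{Step 1: an action on $X$.}
Conjugating the left translations of $\Gamma$ by $f$ gives a cobounded quasi-action on $N\times X$. By Theorem~\ref{B}, it descends to a cobounded quasi-action on $X$, for which the second component of $f$ is coarsely equivariant. By (T1), after rescaling the factors, this is quasi-conjugate to an action $\rho:\Gamma\to G=\Isom(X)$. Fix $o\in X$, and write $y(\gamma)$ for the first component of $f(\gamma)$. A coarsely equivariant map $\Gamma\to X$ is at bounded distance from the orbit map, so
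\[
\gamma\longmapsto(y(\gamma),\rho(\gamma)o)
\]
is a quasi-isometry. Hence there is $R_0>0$ such that, for all $R\ge R_0$ and all $(y,x)\in N\times X$,
\begin{equation}\label{count}
1\le\#\{\gamma:\ y(\gamma)\in B(y,R),\ \rho(\gamma)o\in B(x,R)\}\le C(R).
\end{equation}
Let $J$ be the closure of $\rho(\Gamma)$. It is a cocompact Lie subgroup of $G$.

\smallskip\noindent
\emph{Step 2: $J$ is unimodular.}
Since $N$ is amenable and unimodular, there are probability densities $\chi_k$ on $N$ with $\|\chi_k(\cdot\,b)-\chi_k\|_1\to0$, uniformly for $b$ in compact sets. Define weights on $\Gamma$ and measures on $J$ by
\[
w_k(\gamma)=\int_{B(y(\gamma),R_0)}\chi_k,\qquad \mu_k=\sum_{\gamma\in\Gamma}w_k(\gamma)\,\delta_{\rho(\gamma)}.
\]
Let $K_0=\{j\in J:d(jo,o)\le R_0\}$. By \eqref{count}, the numbers $\mu_k(K)$ are bounded for each compact $K\subset J$, and $\mu_k(jK_0)\ge1$ for every $j\in J$. After passing to a subsequence, $\mu_k$ converges vaguely to a Radon measure $\mu_\infty$. As $K_0$ is compact, $\mu_\infty(jK_0)\ge1$ for every $j$.

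For $\gamma_0\in\Gamma$ and compact $K\subset J$, we claim that
\begin{equation}\label{almost}
\sum_{\rho(\gamma)\in K}|w_k(\gamma\gamma_0)-w_k(\gamma)|\longrightarrow0.
\end{equation}
The two weights are integrals over balls of equal volume. Both balls lie in $B(y(\gamma),R)$, for some $R$ independent of $\gamma$. So the difference of the weights is at most
\[
C\iint_{B(y(\gamma),R)^2}|\chi_k(y_1)-\chi_k(y_2)|\,dy_1\,dy_2.
\]
By \eqref{count}, the balls $B(y(\gamma),R)$ with $\rho(\gamma)\in K$ have bounded overlap. So the sum in \eqref{almost} is at most $C\int_{|b|\le2R}\|\chi_k(\cdot\,b)-\chi_k\|_1\,db$, which tends to zero.

By \eqref{almost}, $\mu_\infty$ is right-invariant under $\rho(\Gamma)$, hence under $J$. It is thus a right Haar measure. The modular homomorphism $j\mapsto\mu_\infty(jK_0)/\mu_\infty(K_0)$ is bounded away from zero, so it is trivial.

\smallskip\noindent
\emph{Step 3: $J$ is discrete.}
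The group $J\cap G^0$ is unimodular and cocompact in the unimodular group $G^0$. So the quotient has an invariant probability measure. By (T2), the Lie algebra of $J$ is an ideal in that of $G$.

Suppose that $J^0$ is nontrivial. Then it is semisimple. It is open in $J$, so $\rho(\Gamma)\cap J^0$ is dense in it, and contains a dense free subgroup by (T3). As $J^0$ is connected and nonabelian, every neighbourhood of the identity contains two noncommuting elements of this free subgroup. Such elements freely generate a free group of rank two. Lifting them, we obtain free generators $\gamma_1,\gamma_2$ of a subgroup of $\Gamma$, with $\rho(\gamma_1),\rho(\gamma_2)$ as close to the identity as we wish.

Apply the isoperimetric inequality of the $4$-regular tree on each coset of this subgroup. It gives an absolute constant $c_0>0$ such that
\[
\sum_{i=1}^2\|p(\cdot\,\gamma_i)-p\|_1\ge c_0\|p\|_1\qquad(p\in\ell^1(\Gamma)).
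\]
Fix, independently of the $\gamma_i$, a nonnegative $\eta\in C_c(J)$ with $\int\eta\,d\mu_\infty=1$. Take $p=w_k\cdot(\eta\circ\rho)$ and let $k\to\infty$. Using \eqref{almost}, we obtain
\[
\sum_{i=1}^2\int_J|\eta(j\rho(\gamma_i))-\eta(j)|\,d\mu_\infty(j)\ge c_0.
\]
This is false when both $\rho(\gamma_i)$ are close enough to the identity. So $J^0$ is trivial, and $\Lambda=\rho(\Gamma)=J$ is a uniform lattice.

\smallskip\noindent
\emph{Step 4: the kernel.}
Let $H=\ker\rho$. Since $K_0$ is finite, $\rho^{-1}(K_0)$ is a finite union of cosets of $H$, and lies within bounded distance of $H$. By left translation and \eqref{count}, the image of each coset of $H$ under $y$ is coarsely dense in $N$, with a uniform constant. The second component of $f$ has uniformly bounded image on each coset. This proves the statement about cosets.

It also shows that $y:H\to N$ is a quasi-isometry for the metric induced from $\Gamma$. So any two elements of $H$ at distance $d$ are joined by a chain in $H$ of $O(d+1)$ steps of bounded length. Thus $H$ is finitely generated and undistorted.

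Geometric amenability is a quasi-isometry invariant \cite[\S4.F]{CH}, so $H$ is amenable. A lattice in $\Isom(X)$ has no nontrivial amenable normal subgroup, a standard consequence of Borel density and the Tits alternative. So $H$ is the largest amenable normal subgroup of $\Gamma$. This completes the proof of Theorem~\ref{A}. \qed

\begin{proof}[Proof of Corollary~\ref{C}]
Part (1) is immediate from Theorem~\ref{B}.

For part (2), let $\Gamma$ be quasi-isometric to $\Sol\times X$, and let $H$ be as in Theorem~\ref{A}. By \cite[Theorem 1.1]{EFW}, a finitely generated group quasi-isometric to $\Sol$ is virtually a lattice in $\Sol$. So $H$ has a characteristic subgroup $\Gamma_1$ of finite index that is such a lattice, say $\Gamma_1=\mathbb Z^2\rtimes_T\mathbb Z$ with $T$ hyperbolic.

The centre of $\Gamma_1$ is trivial. Its outer automorphism group is finite, because $\mathbb Z^2/(T-1)\mathbb Z^2$ is finite and $\langle T\rangle$ has finite index in its normalizer in $\mathrm{GL}_2(\mathbb Z)$. Let $\Gamma_2$ be the centralizer of $\Gamma_1$ in $\Gamma$. Then $\Gamma_1\times\Gamma_2$ is the kernel of $\Gamma\to\operatorname{Out}(\Gamma_1)$, so it has finite index. It follows that $\Gamma_2\to\Lambda$ has finite kernel and image of finite index. The converse is the Milnor--\v Svarc lemma.
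\end{proof}

\end{document}
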